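# The distribution of resonances for obstacles of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the resonances of the Dirichlet Laplacian outside a smooth obstacle in $\mathbb R^d$, $d\ge3$ odd. For almost every small smooth perturbation of any given obstacle, the number of resonances of modulus at most $r$ is asymptotic to $Cr^d$ with $C>0$. No symmetry, convexity or dynamical hypothesis is made. We also prove that every strictly star-shaped obstacle obeys a Weyl law of order $r^{d-1}$ for its purely imaginary resonances.

Both constants come from the limiting distribution of the singular values of the free spectral kernel at complex frequency. We deduce the existence of this limit from a general theorem on linear inequalities for holomorphic functions with exponential weights.

## 1. Introduction

Let $d\ge 3$ be odd, and let $K\subset\mathbb R^d$ be an *obstacle*: the closure of a nonempty bounded open set with smooth boundary, with $\mathbb R^d\setminus K$ connected. The Dirichlet Laplacian on $\mathbb R^d\setminus K$ has a scattering matrix $S(\lambda)$, which acts on $L^2(\mathbb S)$, $\mathbb S=\mathbb S^{d-1}$. It is unitary for real $\lambda$, holomorphic for $\operatorname{Im}\lambda\ge0$ and meromorphic on $\mathbb C$. Its poles are the *resonances*. With multiplicity, they are the negatives of the zeros of $\det S$ in the upper half plane.

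Let $N_K(r)$ be the number of resonances of modulus at most $r$. Melrose [M1] proved that $N_K(r)=O(r^d)$. To our knowledge, an asymptotic formula has been known only for the ball.

Let $T_K(\lambda)$ be the operator on $L^2(K)$ with kernel $\int_{\mathbb S}e^{i\lambda(x-y)\cdot\omega}d\omega$. Writing $s_j$ for singular values, put
$$
\Sigma_K(r,\zeta,w)=\sum_j\log^+\big(e^{-rw}s_j(T_K(r\zeta))\big),\qquad G_K(\zeta,w)=\lim_{r\to\infty}r^{-d}\,\Sigma_K(r,\zeta,w).\tag{1.1}
$$
The limit exists by Theorem 1.2 below.

Fix an obstacle $K_0$ with boundary $\Gamma$ and outward normal $\nu$. Let $e_1,e_2,\dots$ be a real orthonormal basis of Laplace eigenfunctions on $\Gamma$, ordered by eigenvalue, and set
$$
h=\epsilon\sum_{j\ge1}\xi_j\,e^{-(\log j)^2}e_j ,\tag{1.2}
$$
where the $\xi_j$ are independent and uniform in $[-1,1]$. These functions form a bounded set in $C^\infty(\Gamma)$. For $\epsilon>0$ small, $\{x+h(x)\nu(x):x\in\Gamma\}$ bounds an obstacle $K_h$.

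**Main Theorem:** *Let $K_0$ be any obstacle. Almost surely, $K=K_h$ satisfies*
$$
N_K(r)=C(K)\,r^d+o(r^d),\qquad C(K)>0,
$$
*where, with $\mathbb B$ the unit ball,*
$$
C(K)=\frac d{2\pi}\int_0^\pi G_K(e^{i\theta},0)\,d\theta-\frac{2\operatorname{Vol}\mathbb B\,\operatorname{Vol}K}{(2\pi)^d}.\tag{1.3}
$$
*Moreover, every obstacle $K$ satisfies $d\int_0^rN_K(t)\,dt/t\le C(K)r^d+o(r^d)$.*

The proof is given in Section 3, assuming two results that are established in the sections after it. In particular, the obstacles that obey a Weyl law are dense in the $C^\infty$ topology.

On the imaginary axis no randomness is needed. Call $K$ *strictly star-shaped* if $x\cdot\nu>0$ on $\partial K$ for some choice of origin. Every convex obstacle has this property. Let $N_K^{\rm im}(r)$ count the resonances in $-i(0,r]$.

**Theorem 1.1.** *If $K$ is strictly star-shaped, then $G_K(i,\cdot)$ is differentiable at $0$, its derivative there is negative, and*
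$$
N^{\rm im}_K(r)=-\tfrac12\,\partial_wG_K(i,0)\,r^{d-1}+o(r^{d-1}).
$$

Lax and Phillips [LP] bounded $N_K^{\rm im}$ below and above, to leading order, by the counting functions of an inscribed and a circumscribed ball. Their two constants agree only when $K$ is a ball. Theorem 1.1 is proved in Section 6.

Both results rest on the following.

**Theorem 1.2.** *The limit in (1.1) exists for every obstacle $K$, every $\zeta\in\mathbb C\setminus\{0\}$ and every $w\in\mathbb R$.*

To prove the Main Theorem, we show in Section 4 that $\log|\det S(r\zeta)|$ is close to $\Sigma_K(r,\zeta,0)$ with high probability. For this we adapt to boundary perturbations Sjöstrand's method for lifting small singular values [Sj1]. Theorem 1.2 and Jensen's formula then give the count.

The closest earlier result for obstacles is due to Zworski [Z] and Stefanov [St].

**Theorem 1.3** ([St, Theorem 1 and Corollary 1])**.** *There is $A_d>0$ such that the ball of radius $R$ has $A_dR^dr^d+o(r^d)$ resonances of modulus at most $r$. Any obstacle $K$ inside that ball satisfies*
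$$
d\int_0^r\frac{N_K(t)}t\,dt\le\Big(A_dR^d+\frac{2\operatorname{Vol}\mathbb B\,\operatorname{Vol}(R\mathbb B\setminus K)}{(2\pi)^d}\Big)r^d+o(r^d).
$$

The Main Theorem differs from this in three respects.

- The obstacle may have any shape. It may be disconnected or trapping.
- The upper bound depends on $K$ itself rather than on an enclosing ball, and it is attained almost surely.
- The constant is given by a limit rather than in closed form. We obtain no remainder estimate, and we do not know whether exceptional obstacles exist.

The reason for these differences is as follows. About $r^{d-1}$ singular values of $T_K(r\zeta)$ are exponentially large in $r$, and this accounts for the order $r^d$. For a ball they are computed from Bessel functions. In general there is no such formula, and one has to compare different frequencies $r$ directly. For weighted spaces of holomorphic functions this is done by multiplying functions together (see for instance [BB]), but solutions of the Helmholtz equation cannot be multiplied.

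The main technical work is to find a substitute. In Section 5 a Leja-type selection of points reduces Theorem 1.2 to finitely many linear inequalities for holomorphic functions, with weights $e^{r\varphi}$. In Appendices A and B we prove that such a system, if solvable along one sequence $r\to\infty$, is solvable with an arbitrarily small loss for all large $r$. We record exponential growth by sheaves with an extra real variable, an idea from [T, DK]; see [Ku] for a semiclassical version.

For potentials supported in a ball, generic sharpness of the upper bound and generic Weyl asymptotics are studied in [C2, DV, Cu], by comparison with radial potentials. Sjöstrand [Sj2] proved a Weyl law near the real axis for randomly perturbed semiclassical potentials. Sjöstrand and Zworski [SZ] counted the resonances in bands near the real axis for convex obstacles with pinched curvature. Christiansen [C1] showed that $N_K$ has order of growth $d$ for many star-shaped obstacles.

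## 2. The scattering matrix, $S(\lambda)$

Throughout, $n=d-1$ and $\lambda=r\zeta$, with $\zeta$ fixed and $r$ large. Constants are independent of $r$. In Sections 2 and 4 they are also uniform over the family (1.2). We write
$$
Q=\{z\in\mathbb C^d:z\cdot z=1\},\qquad Q_R=\{z\in Q:\max_k|z_k|\le R\},
$$
$$
\mathcal Hf(x)=\int_{\mathbb S}e^{i\lambda x\cdot\omega}f(\omega)\,d\omega,\qquad Jf(\omega)=f(-\omega).
$$
Transposes are taken with respect to the bilinear extension of the real inner product. Thus $T_K=\mathcal HJ\mathcal H^t$ when $\mathcal H$ is regarded as a map into $L^2(K)$.

### 2.1. Exponentially bounded functions

**Lemma 2.1.** *Let $K$ be an obstacle and $\Omega$ a bounded neighbourhood of it in $\mathbb C^d$, or let $K=\mathbb S$ and $\Omega=Q_2$. For each $L>0$ there is $C$ such that, for $r\ge C$, $\delta\le 1/C$ and $U$ holomorphic on $\Omega$,*
$$
\sup_{\operatorname{dist}(z,K)\le\delta}|U(z)|\le r^Ce^{Cr\sqrt\delta}\,\|U\|_{L^2(K)}+e^{-Lr}\sup_\Omega|U|.
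$$

*Proof.* Each point of $K$ lies in a closed cube of fixed small size contained in $K$; for the sphere we work in analytic charts. On a fixed complex neighbourhood of the cube, $U$ differs from its Taylor polynomial $P$ of degree $k=\lceil (L+1)r\rceil$ by at most $C4^{-k}\sup_\Omega|U|$. Expansion in Legendre polynomials gives $|P|\le k^Ce^{Ck\sqrt\delta}\|P\|_{L^2(\text{cube})}$ within distance $\delta$ of the cube. These two bounds imply the lemma. ∎

Let $K'$ be the $2r^{-2}$-neighbourhood of an obstacle $K$. The lemma and Cauchy's estimates give, for each $k$ and $L$,
$$
\|\mathcal Hf\|_{C^k(K')}\le r^C\|\mathcal Hf\|_{L^2(K)}+e^{-Lr}\|f\|.\tag{2.1}
$$
Replacing the kernel of $\mathcal H$ by piecewise Taylor polynomials in $\omega$ shows that, as a map into $H^1$ of a fixed ball,
$$
s_j(\mathcal H)\le \exp(Cr-j^{1/n}/C).\tag{2.2}
$$
So only $O(r^n)$ singular values exceed any given level $e^{-Lr}$.

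We shall also use an elementary factorization for operators between Hilbert spaces:
$$
\|Bf\|\le\alpha\|B'f\|+\varepsilon\|f\|\ \text{ for all } f\quad\Longrightarrow\quad B=XB'+X',\quad \|X\|\le2\alpha,\ \ \|X'\|\le2\varepsilon.\tag{2.3}
$$
To prove it, extend the bounded map $(\alpha B'f,\varepsilon f)\mapsto Bf$ to the whole direct sum.

### 2.2. The kernel of $S(\lambda)$

Suppose that $\operatorname{Im}\zeta>0$. The form $b(u,u')=\int(\nabla u\cdot\nabla u'-\lambda^2uu')$ then satisfies
$$
|b(u,\bar u)|\ge c\big(\|\nabla u\|^2+r^2\|u\|^2\big).
$$
Given an entire solution $U$ of $(\Delta+\lambda^2)U=0$, let $v_U\in H^1(\mathbb R^d)$ equal $U$ on $K$ and solve the same equation outside $K$. Then $(-\Delta-\lambda^2)v_U=\phi_U\,\delta_{\partial K}$, where $\phi_U$ is the exterior normal derivative of $U-v_U$. Put
$$
m_K(U,U')=b(v_U,v_{U'})=\int_{\partial K}\phi_U\,U'.
$$
The wave scattered by $U$ is $-v_U$. Its far field gives the standard formula (compare [DZ, Theorem 4.26])
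$$
(S(\lambda)-\operatorname{Id})f(\theta)=-c_d\lambda^{d-2}\,m_K(\mathcal Hf,e^{-i\lambda x\cdot\theta}),\qquad c_d=\tfrac i2(2\pi)^{1-d}.\tag{2.4}
$$
If $\partial K$ moves with outward normal velocity $V$, Hadamard's variational formula reads
$$
\dot m_K(U,U')=\int_{\partial K}V\phi_U\phi_{U'}.\tag{2.5}
$$

**Lemma 2.2.** *Fix $h_0$ of the form (1.2), and let $K^+$ be the $r^{-2}$-neighbourhood of $K_{h_0}$. For complex $h$ with $\|h-h_0\|_{C^1}<r^{-5}$ there are operators $M_h=M_h^t$ on $H^1(K^+)$, holomorphic in $h$ and of norm at most $r^C$, with the following property. For real smooth $h$, the bilinear form of $M_h$ agrees with $c_d\lambda^{d-2}m_{K_h}$ on entire solutions.*

*Proof.* Take $\chi\in C_c^\infty(K^+)$ equal to $1$ on the $r^{-2}/2$-neighbourhood of $K_{h_0}$, with derivatives bounded by powers of $r$. Let $R_h$ be the exterior Dirichlet resolvent of $K_h$. Then $v_U=\chi U+R_h[\Delta,\chi]U$, so
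$$
m_{K_h}(U,U')=b(\chi U,\chi U')-\int \big(R_h[\Delta,\chi]U\big)\,[\Delta,\chi]U'.
$$
The right side is a symmetric form on all of $H^1(K^+)$.

Pull $b$ back by a diffeomorphism taking $K_{h_0}$ to $K_h$. We choose it affine in $h$, equal to the identity where $\chi\ne1$, and within $O(r^{-3})$ of the identity in $C^1$. The pulled back form is holomorphic in $h$ and stays coercive for complex $h$. The Lax–Milgram lemma completes the proof. ∎

## 3. Proof of the main theorem

Besides Theorem 1.2, which is proved in Section 5, we need the following result from Section 4.

**Proposition 3.1.** *Let $\operatorname{Im}\zeta>0$. Every obstacle satisfies*
$$
\log|\det S(r\zeta)|\le\Sigma_K(r,\zeta,0)+Cr^n\log r.
$$
*For $K=K_h$ and each large $r$, with probability at least $1-r^{-2}$,*
$$
\log|\det S(r\zeta)|\ge\Sigma_K(r,\zeta,0)-Cr^n(\log r)^5 .
$$

We also use two known facts. By [St, Theorem 5],
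$$
\log|\det S(\lambda)|\le C(1+|\lambda|^d),\qquad \operatorname{Im}\lambda\ge0.\tag{3.1}
$$
Jensen's formula and the Weyl law for the scattering phase [M2] give (see [St, Lemma 2 and Proposition 2])
$$
\mathcal M(r):=d\int_0^r\frac{N_K(t)}t\,dt=\frac d{2\pi}\int_0^\pi\log|\det S(re^{i\theta})|\,d\theta-\frac{2\operatorname{Vol}\mathbb B\operatorname{Vol}K}{(2\pi)^d}\,r^d+o(r^d).\tag{3.2}
$$

*Proof of the Main Theorem.* The upper bound for all obstacles follows from (3.1), (3.2), Proposition 3.1, Theorem 1.2 and Fatou's lemma.

Now let $K=K_h$ and $u_r(\zeta)=r^{-d}\log|\det S(r\zeta)|$ for $r\in\mathbb N$. By the Borel–Cantelli lemma and Fubini's theorem, almost surely $u_r\to G:=G_K(\cdot,0)$ almost everywhere in the upper half plane. Fix such an $h$. The $u_r$ are subharmonic and locally uniformly bounded above, so they converge in $L^1_{\rm loc}$.

We need convergence up to the real axis. Let $D_t=\{|\zeta|<t,\ \operatorname{Im}\zeta>0\}$. On $D_3$ write $u_r=P_r-p_r$, where $P_r$ is the Poisson integral of $u_r$ and $p_r\ge0$ is a Green potential. Since $N_K(3r)=O(r^d)$, the $p_r$ are bounded in $L^2(D_3)$.

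The boundary values of $P_r$ vanish on the diameter and are bounded above on the arc. Also $P_r(i)$ is bounded below, because $P_r\ge u_r$ and $u_r$ converges in $L^1_{\rm loc}$. On the arc, the Poisson kernel at any point of $D_2$ is at most a constant times the Poisson kernel at $i$. Hence the $P_r$ are bounded on $D_2$. So $u_r$ is bounded in $L^2(D_2)$, and $u_r\to G$ in $L^1(D_2)$.

By its definition, $G$ is homogeneous of degree $d$. Thus (3.2) shows that $r^{-d}\mathcal M(rt)\to C(K)t^d$ in $L^1(0,2)$. Since $\mathcal M$ is monotone, $\mathcal M(r)=C(K)r^d+o(r^d)$ as $r\to\infty$ through all real values. In particular $C(K)\ge0$. Since $N_K$ is monotone, it has the same asymptotics [St, Lemma 1].

Suppose that $C(K)=0$. Then $N_K(r)=o(r^d)$, so $G$ agrees almost everywhere with a harmonic function. By homogeneity this function is $|\zeta|^d(a\sin d\theta+b\cos d\theta)$, where $\theta=\arg\zeta$. But $G\ge0$ for $0<\theta<\pi$, and $d\ge3$, so $a=b=0$. Now (1.3) gives $C(K)<0$, a contradiction. ∎

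## 4. Determinants and random perturbations

We prove Proposition 3.1. Fix $h_0$, and regard $\mathcal H$ as a map into $H^1(K^+)$. The compact symmetric operator $\tilde T=\mathcal HJ\mathcal H^t$ has a Takagi decomposition
$$
\tilde T=\sum_j t_j\,U_j\otimes U_j,
$$
where the $U_j$ are orthonormal and the $t_j$ are the singular values. By (2.1)–(2.3),
$$
\sum_j\log^+t_j=\Sigma_{K_h}(r,\zeta,0)+O(r^n\log r)\tag{4.1}
$$
for all $h$ of the form (1.2) with $\|h-h_0\|_{C^1}<r^{-5}$.

Let $\Theta=\operatorname{diag}(\min(1,1/t_j))$ on $\ell^2$. Let $Y$ map the $j$th basis vector of $\ell^2$ to $\min(1,t_j)^{1/2}U_j$. By (2.4) and Lemma 2.2,
$$
\det S(\lambda)=\det(\operatorname{Id}-M_h\tilde T)=\det B_h\cdot\prod_j\max(1,t_j),\qquad B_h=\Theta-Y^tM_hY.\tag{4.2}
$$
By (2.2), $B_h-\operatorname{Id}$ is the sum of an operator of rank $O(r^n)$ and norm at most $r^C$, and an operator of trace norm at most $1/2$. Hence
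$$
-Cr^n\log\big(2+\|B_h^{-1}\|\big)\le\log|\det B_h|\le Cr^n\log r,\tag{4.3}
$$
also for complex $h$. Taking $K_0=K$ and $h=h_0=0$ proves the first part of the proposition.

**Lemma 4.1.** *There is $C_0$ with the following property. By changing the coordinates $\xi_j$ of $h_0$ with $j\le r^{C_0}$, each by at most $r^{-7}$, one can reach a real $h_*$ with $\|B_{h_*}^{-1}\|\le e^{3(\log r)^3}$.*

*Proof.* Let $B^0_h$ and $Y_0$ be the truncations of $B_h$ and $Y$ to the $O(r^n)$ indices with $t_j\ge e^{-r}$. Then $B_h=(B_h^0\oplus\operatorname{Id})+O(e^{-r/3})$, so it suffices to treat $B_h^0$. Since $U_j=\tilde T\bar U_j/t_j$, each $Y_0y$ has the form $\mathcal Hf$ with $\|f\|\le e^{Cr}\|y\|$. Thus (2.1) applies to it.

Let $\tau\le e^{-(\log r)^3}$. Suppose that $B^0_h$ has exactly $p>0$ singular values below $\tau$, and let $\mathcal V$ be the span of the corresponding right singular vectors. For a unit vector $y\in\mathcal V$ and $U=Y_0y$,
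$$
\|\Theta y\|\le\tau+r^C\|U\|,\qquad\|\Theta y\|^2+\|U\|^2\ge1 .
$$
Hence $\|U\|\ge r^{-C}$. By (2.1), $\|U\|_{L^2(K_h)}\ge r^{-C}$ and $\|U\|_{C^k(K^+)}\le r^{C_k}$. On $K_h$ the function $U$ is the single layer potential of $\phi_U$, so $\|\phi_U\|_{L^2}\ge r^{-C}$. Elliptic regularity gives $\|\phi_U\|_{C^k}\le r^{C_k}$.

Let $\phi=(\phi_1,\dots,\phi_p)^t$ correspond to an orthonormal basis of $\mathcal V$, transported to $\Gamma$. By (2.5), the derivative of $B_h^0$ in a direction $g$, as a bilinear form on $\mathcal V$, is
$$
\dot B(g)=-c_d\lambda^{d-2}\int_\Gamma g\,\rho\,\phi\phi^t,
$$
with $\rho$ smooth and positive.

The integral of $|\det(\phi_i(x_j))|^2$ over $\Gamma^p$ is $p!$ times the Gram determinant of the $\phi_i$. So there are points $x_1,\dots,x_p$ with $|\det(\phi_i(x_j))|\ge r^{-Cp}$. For $g_0=\sum_j\delta_{x_j}/\rho(x_j)$, the matrix $\dot B(g_0)$ has norm at most $r^C$ and determinant of modulus at least $r^{-Cp}$. After enlarging $C$, at least $p/2$ of its singular values exceed $2r^{-C}$.

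Let $g$ be the projection of $g_0$ to the span of the $e_j$ with $j\le r^{C_0}$. By taking $C_0$ large we make $\|g-g_0\|_{H^{-d}}$ smaller than any prescribed power of $1/r$. So $\dot B(g)$ has at least $p/2$ singular values above $r^{-C}$.

In a Takagi basis, $B_h^0=B'\oplus B''$ with $\|B'\|<\tau$ and $\|(B'')^{-1}\|\le1/\tau$. Take $t=\tau r^{-C_1}$, with $C_1$ large. In $B^0_{h+tg}$ the second diagonal block has inverse of norm at most $2/\tau$. Its Schur complement is
$$
B'+t\dot B(g)+O(t^2r^C/\tau),
$$
and the triangular factors in the block decomposition are close to the identity. One of $B'$ and $B'+t\dot B(g)$ has at least $p/4$ singular values above $tr^{-C}/2$. Therefore one of $B^0_h$ and $B^0_{h+tg}$ has at most $3p/4$ singular values below $\tau r^{-C_2}$, where $C_2$ is independent of $\tau$ and $h$.

Start from $h_0$ and $\tau=e^{-(\log r)^3}$, and repeat this step $O(\log r)$ times. At the end no singular value lies below $e^{-2(\log r)^3}$. Each $\xi_j$ has changed by at most $e^{-(\log r)^3+C(\log r)^2}<r^{-7}$. ∎

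*Proof of the second part of Proposition 3.1.* Let $N_0=\lfloor r^{C_0}\rfloor$, and fix the $\xi_j$ with $j>N_0$. Divide $[-1,1]^{N_0}$ into equal cubes of side between $r^{-6}$ and $2r^{-6}$. Consider one cube, and let $h_0$ correspond to its centre.

Put $\beta=Cr^n(\log r)^3$. By (4.3), $\det B_h$ is holomorphic and bounded by $e^\beta$ on the concentric polydisc whose radius is ten times the side. By Lemma 4.1, $|\det B_h|\ge e^{-\beta}$ at some point $\xi^*$ of the cube.

For $\xi'$ on the boundary of the cube, apply Cartan's minimum modulus estimate on the disc $\{\xi^*+t(\xi'-\xi^*):|t|\le9\}$. It shows that the set of $t\in[0,1]$ where $\log|\det B_h|<-\beta(\log r)^2$ has length at most $Ce^{-c(\log r)^2}$. In polar coordinates about $\xi^*$, the variable $t$ has density $N_0t^{N_0-1}\le N_0$. So the bad set occupies a fraction at most $CN_0e^{-c(\log r)^2}\le r^{-2}$ of the cube. Now use (4.1) and (4.2). ∎

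## 5. The asymptotic distribution of singular values

We prove Theorem 1.2. Fix $K$, $\zeta$ and $w$, and write
$$
e_x(z)=e^{i\lambda x\cdot z},\qquad Ef=\int_Ke_x\,f(x)\,dx,\qquad T=T_K(\lambda).
$$
Then $Ef$ is holomorphic on $Q$, and $Tf(y)=\int_{\mathbb S}e_{-y}\,Ef\,d\omega$. We study the convex sets
$$
\mathfrak B_r=\{Ef:\ \|f\|^2+e^{-2rw}\|Tf\|^2\le1\}.
$$

### 5.1. Multiplication by polynomials

**Lemma 5.1.** *Given $\eta,L>0$, the following holds for small $\delta$, large $R$, and then large $r$. Let $P$ be either*

*(a) a polynomial of degree at most $\delta r$ whose coefficients have moduli summing to at most $1$, or*

*(b) a function holomorphic near $Q_R$, with $|P|\le1$ on $Q_R$.*

*For each complex measure $\mu$ on $K$ of mass at most $1$, there is $f$ with $\|f\|\le e^{\eta r}$ and*
$$
\Big|P\int e_x\,d\mu(x)-Ef\Big|\le e^{-Lr}\quad\text{on }Q_2 .
$$

*Proof.* (a) Let $\sigma$ be a measure on $Q_2$ and put $U(x)=\int e_x\,d\sigma$. Then $\int Pe_x\,d\sigma=P(\partial/i\lambda)U(x)$. If $\delta$ is small compared with $\delta_1$, Cauchy's estimates bound this by the supremum of $|U|$ on the complex $\delta_1$-neighbourhood of $K$. For small $\delta_1$, Lemma 2.1 bounds that supremum by $e^{\eta r}\|U\|_{L^2(K)}+\frac12e^{-Lr}\|\sigma\|$. The claim follows from the Hahn–Banach theorem.

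(b) By Cartan's Theorem B and the open mapping theorem, $P$ extends to the polydisc of radius $R/2$ with a bound $C_R$. Truncating its Taylor series at degree $\delta r$ changes it by $O((8/R)^{\delta r})$ on $Q_2$. For large $R$ this reduces (b) to (a). ∎

The lemma also holds with $-\lambda$ in place of $\lambda$. Apply that version to $Pe_{-y}$, with $L$ large. This gives
$$
\Big|\int_{\mathbb S}FPe_{-y}\,d\omega\Big|\le2e^{(w+\eta)r}\qquad(F\in\mathfrak B_r,\ y\in K).\tag{5.1}
$$
Combining (5.1) with the lemma and renaming $\eta$ and $L$, we obtain
$$
P\,\mathfrak B_r\subset e^{\eta r}\mathfrak B_r+O(e^{-Lr})\quad\text{on }Q_2,\qquad\text{for }P\text{ as in (a)}.\tag{5.2}
$$

### 5.2. Changing the frequency

**Lemma 5.2.** *Let $V_1,\dots,V_k$ be compact subsets of the interior of $Q_2$, and let $c,c_1,\dots,c_k\in\mathbb R$. Suppose that along some sequence $r\to\infty$ there are $F_r\in\mathfrak B_r$ and $z_r\in\mathbb S$, with $z_r\to z_*$, such that*
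$$
|F_r|\le e^{rc_i}\ \text{ on a fixed neighbourhood of }V_i,\qquad|F_r(z_r)|\ge e^{rc}.
$$
*Then for every $\eta>0$ and **every** sufficiently large $r$ there is $F\in\mathfrak B_r$ with $|F|\le e^{rc_i}$ on each $V_i$ and $|F(z_*)|\ge e^{r(c-\eta)}$.*

*Proof.* We rewrite membership in $\mathfrak B_r$ as a system to which Theorem A.1 applies. The first step is to express integration over $\mathbb S$ in terms of Čech cochains.

Cover $\mathbb C^d$ by the interiors of a periodic family of small closed polydiscs. Let $U_\alpha$ be the intersections of these polydiscs with $Q$. All finite intersections $U_I$ are polynomially convex. By Theorem B, the finitely supported cochains of germs of holomorphic functions along the $U_I$, with coboundary $\check\delta$, compute $H_c^*(Q,\mathcal O)$.

Let $\varpi$ be the nowhere vanishing holomorphic $n$-form on $Q$ extending $d\omega$, and let $\chi_\alpha$ be a subordinate partition of unity. By Serre duality [Se], the pairing
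$$
\langle\Phi,g\rangle=\sum_I\int_Qg\,\Phi_I\,\chi_{\alpha_0}\,d\chi_{\alpha_1}\wedge\dots\wedge d\chi_{\alpha_n}\wedge\varpi
$$
identifies $H^n_c(Q,\mathcal O)$ with the dual of $\mathcal O(Q)$. If the polydiscs are small enough, the Poincaré dual of $\mathbb S$ is represented by a finitely supported cocycle $\theta$ with *constant* entries. We normalize it so that $\langle\theta,g\rangle=\int_{\mathbb S}g\,d\omega$.

Take $L$ large, and take $R$ as in Lemma 5.1 and so large that $Q_{R/2}$ contains the support of $\theta$. By polynomial approximation, for $u$ holomorphic on the interior of $Q_R$ and any cochain $\Psi$,
$$
\int_{\mathbb S}ug\,d\omega=\langle u\theta-\check\delta\Psi,g\rangle.\tag{5.3}
$$
Suppose that $u$ is bounded and that the left side has modulus at most $\varepsilon\sup_{Q_R}|g|$ for all $g\in\mathcal O(Q)$. Then there is $\Psi$ with
$$
|u\theta-\check\delta\Psi|\le C_R\,\varepsilon,\qquad|\Psi|\le C_R(\sup|u|+\varepsilon),\tag{5.4}
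$$
where the finite support of $\Psi$ and the neighbourhoods on which these bounds hold depend only on $R$.

Indeed, by Hahn–Banach the functional is given by a measure on $Q_R$ of mass at most $\varepsilon$. Every such measure is represented by a cocycle, and every cocycle that pairs to zero is a coboundary. Each cochain space is a countable union of Banach spaces, obtained by fixing the support and the neighbourhoods. Baire's theorem and the open mapping theorem therefore make both steps uniform.

Choose $R'>R$ so that $Q_{R'}$ contains all the $U_I$ involved. Choose $x_1,\dots,x_p\in K$ so dense that every $x\in K$ has some $x_l$ with $e^{-\eta r}\le|e_x/e_{x_l}|\le e^{\eta r}$ on $Q_{R'}$. Consider the following system for functions $F_1,\dots,F_p$ and cochains $\Psi_1,\dots,\Psi_p$, where $F=\sum_lF_l$:
$$
\begin{aligned}
|F_l|&\le e^{2\eta r}|e_{x_l}|&&\text{on }Q_R,\\
|(F\theta-\check\delta\Psi_l)_I|&\le e^{(w+2\eta)r}|e_{x_l}|&&\text{on }U_I,\\
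|F|&\le e^{rc_i}&&\text{on }V_i.
\end{aligned}
$$
Along the given sequence it has exponentially bounded solutions with $F=F_r$, valid on fixed neighbourhoods. To obtain the $F_l$, split the integral defining $F_r$ according to the points $x_l$. To obtain $\Psi_l$, apply (5.1) and (5.4) to $u=F_re_{-x_l}$, and multiply the resulting cochain by $e_{x_l}$. We extend all these functions off $Q$ by the retraction $z\mapsto z/\sqrt{z\cdot z}$.

By Theorem A.1, for all large $r$ there is a solution with the right sides multiplied by $e^{\eta r}$ and with $|F(z_*)|\ge e^{r(c-\eta)}$. By Lemma 5.1(b), $F=Ef+O(e^{(3\eta-L)r})$ on $Q_2$, with $\|f\|\le pe^{4\eta r}$. By (5.3) with $g=e_{-y}$, we have $|Tf(y)|\le Ce^{(w+4\eta)r}$ on $K$. So $e^{-5\eta r}Ef$ has the required properties, with $7\eta$ in place of $\eta$. ∎

### 5.3. Proof of Theorem 1.2

Let $E_w=E(1+e^{-2rw}T^*T)^{-1/2}:L^2(K)\to L^2(\mathbb S)$. It maps the unit ball onto $\mathfrak B_r$. Fix a large $A$, and put
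$$
\mathcal D(X)=\sum_j\log^+\big(e^{Ar}s_j(X)\big).
$$
We have the identity
$$
\det(1+e^{-2rw}T^*T+e^{2Ar}E^*E)=\det(1+e^{-2rw}T^*T)\,\det(1+e^{2Ar}E_w^*E_w).
$$
Since $T^*T\le e^{2Cr}E^*E$, this identity and (2.2) give
$$
\Sigma_K(r,\zeta,w)+\mathcal D(E_w)=\mathcal D(E)+O(r^n)\qquad\text{for }w\ge C-A.
$$
The first term vanishes for large $w$. It therefore suffices to show that $r^{-d}\mathcal D(E_w)$ converges for each $w$. Let $D$ be its upper limit, and fix a sequence along which this is attained.

*Selection of points.* Fix $\eta>0$, then $L$ large, then $\delta$ small. Vanishing to order $\delta r$ at a point of $Q$ imposes $k\sim(\delta r)^n/n!$ linear conditions. At most $C_0r^n$ singular values of $E_w$ exceed $e^{-Ar}$. Fix an integer $M$ with $C_0r^n\le Mk\le C_1r^n$ for large $r$, where $C_1$ is independent of $\eta$ and $\delta$.

For $j=1,\dots,M$ in turn, choose $F_{j,r}\in\mathfrak B_r$ and $z_{j,r}\in\mathbb S$ to maximize $|F(z)|$ among the functions that vanish to order $\delta r$ at $z_{1,r},\dots,z_{j-1,r}$. Passing to a subsequence, we may assume that
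$$
z_{j,r}\to z_j,\qquad r^{-1}\log|F_{j,r}(z_{j,r})|\to\psi_j\in[-\infty,\infty).
$$
The min–max principle gives $s_{(j-1)k+1}(E_w)\le C|F_{j,r}(z_{j,r})|$. Hence
$$
D\le\frac{\delta^n}{n!}\sum_j(A+\psi_j)^+.\tag{5.5}
$$
Discard the indices with $\psi_j\le-A$.

*Passing to all frequencies.* Let $\rho$ be small and $i<j$. By the Schwarz lemma, $|F_{j,r}|\le e^{Cr}\rho^{\delta r}$ within distance $2\rho$ of $z_i$. Lemma 5.2 gives, for all large $r$, functions $F_j\in\mathfrak B_r$ that obey this bound within distance $\rho$ of each $z_i$, $i<j$, and satisfy $|F_j(z_j)|\ge e^{r(\psi_j-\eta)}$.

Let $y_j$ be the linear coordinates at $z_j$ given by projection to the tangent space. Put $\delta'=(1-\eta)\delta$. Let $X$ be the square matrix whose columns list the Taylor coefficients of order less than $\delta'r$, at all the $z_i$, of the functions $y_j^\alpha F_j$ with $|\alpha|<\delta'r$.

The blocks of $X$ with $i<j$ have entries at most $e^{Cr}\rho^{(\delta-\delta')r}$. This is below $e^{-(A+1)r}$ if $\rho$ is small. The diagonal blocks are triangular, with diagonal entries $F_j(z_j)$. Deleting the small blocks changes $\mathcal D(X)$ by $O(1)$, and $\mathcal D(X')\ge\log|\det(e^{Ar}X')|$ for every square matrix $X'$. Therefore
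$$
\liminf_{r\to\infty}r^{-d}\mathcal D(X)\ge\frac{(\delta')^n}{n!}\sum_j(A+\psi_j-\eta)\ge(1-\eta)^nD-C_1\eta.\tag{5.6}
$$

*Comparison with $E_w$.* Since $\delta$ is small, (5.2) gives $y_j^\alpha F_j=E_wf_{j\alpha}+O(e^{-Lr})$ on $Q_2$, with $\|f_{j\alpha}\|\le e^{2\eta r}$. By Lemma 2.1 and Cauchy's estimates, the Taylor coefficients of order less than $\delta r$ of a function $U$ at a point of $\mathbb S$ are at most
$$
e^{2\eta r}\Big(\|U\|_{L^2(\mathbb S)}+e^{-Lr}\sup_{Q_2}|U|\Big).
$$
Let $Y$ be the operator with columns $f_{j\alpha}$. Then $\|Y\|\le e^{3\eta r}$, and
$$
\|Xa\|\le e^{3\eta r}\|E_wYa\|+e^{-(A+1)r}\|a\|.
$$
Since $X$ has size at most $C_1r^n$, it follows that $\mathcal D(X)\le\mathcal D(E_w)+7C_1\eta r^d$. Combining this with (5.6) and letting $\eta\to0$ gives $\liminf r^{-d}\mathcal D(E_w)\ge D$. ∎

## 6. Imaginary resonances

We prove Theorem 1.1. Take $\lambda=ir$. By (2.4) and a dilation, $S(ir)=\operatorname{Id}-J'\mathcal A(r)$, where $J'=(-1)^{n/2}J$ and
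$$
\langle\mathcal A(r)f,f\rangle=|c_d|\min\Big\{\|v\|_{H^1(\mathbb R^d)}^2:\ v=\int_{\mathbb S}e^{-x\cdot\omega}f(\omega)\,d\omega\ \text{ on }rK\Big\}.
$$

We begin with the monotonicity argument of [LP]. By (2.5) and $x\cdot\nu>0$, the derivative $\mathcal A'(r)$ is positive definite. Hence the order of a zero of $\det S(ir)$ equals $\dim\ker(J'-\mathcal A(r))$.

If $Z$ is compact and self-adjoint, the $j$th positive eigenvalue of $XZX^*$ is at most $\|X\|^2$ times that of $Z$. Consequently the positive eigenvalues of
$$
Z(r)=\mathcal A(r)^{1/2}J'\mathcal A(r)^{1/2}
$$
are nondecreasing in $r$. They are continuous and tend to $0$ as $r\to0$. Each takes the value $1$ at most once, because resonances are isolated. So if $n(r,w)$ is the number of eigenvalues of $Z(r)$ that are at least $e^{rw}$, then
$$
N_K^{\rm im}(r)=n(r,0).
$$

Regard $\mathcal H$ as a map into $L^2(K)$, so that $T=T_K(ir)=\mathcal HJ\mathcal H^*$. By (2.1),
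$$
c\|\mathcal Hf\|\le\|\mathcal A^{1/2}f\|\le r^C\|\mathcal Hf\|+e^{-Lr}\|f\|.
$$
By (2.3), the positive eigenvalues of $Z(r)$ and of $(-1)^{n/2}T$ agree up to factors $r^{\pm C}$ and errors $e^{-r}$.

The positive eigenvalues of $T$ and of $-T$ agree in the same sense. To see this, let $\gamma_1,\dots,\gamma_d$ be anticommuting Hermitian matrices with square $1$. Let $\gamma$ be multiplication by $\sum_k\omega_k\gamma_k$ on vector-valued functions. Then $\gamma J\gamma=-J$, so
$$
-T\otimes1=(\mathcal H\gamma)J(\mathcal H\gamma)^*,\qquad \mathcal H\gamma=-r^{-1}\sum_k\gamma_k\partial_k\mathcal H .
$$
By (2.1) and (2.3), $\mathcal H\gamma=X\mathcal H+O(e^{-Lr})$ with $\|X\|\le r^C$. This gives the comparison in both directions.

The functions $r^{-d}\Sigma_K(r,i,\cdot)$ are convex, and they converge by Theorem 1.2. Their derivatives count singular values of $T$. So at every $w>-1$ where $G_K(i,\cdot)$ is differentiable,
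$$
r^{-n}\,n(r,w)\to\ell(w):=-\tfrac12\,\partial_wG_K(i,w).
$$

It remains to show that $\ell(0-)=\ell(0+)$. For small $\delta$, the set $(1+\delta)K$ contains the $c\delta$-neighbourhood of $K$. Solutions of $\Delta U=U$ satisfy $|U(x)|\le Ce^{-t/2}\|U\|_{L^2(B(x,t))}$ for $t\ge1$, by the mean value formula. Hence
$$
\mathcal A(r)\le e^{-c'\delta r}\mathcal A((1+\delta)r)
$$
for large $r$. It follows that $n(r,-c'\delta/2)\le n((1+\delta)r,c'\delta/4)$, and so $\ell(0-)\le(1+\delta)^n\ell(0+)$. Letting $\delta\to0$ proves the differentiability at $0$ and the asymptotic formula. The constant is positive because $N^{\rm im}_K(r)\ge cr^{d-1}$ for large $r$ [LP]. ∎

## Appendix A. Linear inequalities with exponential weights

Let $U_1,\dots,U_p\subset\mathbb C^m$ be polynomially convex compact sets. Let $V_0=\{z_0\}$, and let $V_1,\dots,V_N$ be compact. For $0\le k\le N$ let $\ell_k(F)=\sum_ia_{ki}F_i$, where the $a_{ki}$ are constants that vanish unless $V_k\subset U_i$. Let $\varphi_1,\dots,\varphi_N$ be continuous real functions on $\mathbb C^m$.

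**Theorem A.1.** *Suppose that along some sequence $r\to\infty$ there are functions $F_{i,r}$, holomorphic and bounded by $e^{Ar}$ on fixed neighbourhoods of the $U_i$, and points $z_r\to z_0$, such that*
$$
|\ell_k(F_r)|\le e^{r\varphi_k}\ \text{ on a fixed neighbourhood of }V_k\quad(k\ge1),\qquad|\ell_0(F_r)(z_r)|\ge e^{rc}.
$$
*Then for every $\eta>0$ and every sufficiently large $r$ there are $F_i$, holomorphic near $U_i$, with*
$$
|\ell_k(F)|\le e^{r(\varphi_k+\eta)}\ \text{ on }V_k\quad(k\ge1),\qquad|\ell_0(F)(z_0)|\ge e^{r(c-\eta)}.
$$

We use the sheaf theory of [KS]. All sheaves are sheaves of complex vector spaces. For a locally closed set $Z$, we write $\mathbb C_Z$ for the constant sheaf on $Z$ extended by zero.

### A.1. Sheaves of exponentially bounded functions

Let $X\subset\mathbb C^m$ be a closed ball containing the $U_i$ and $V_k$. Put $Y=X\times[0,\infty)$, with points $(z,t)$ and projection $\pi:Y\to X$.

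Fix an ultrafilter $\mathfrak U$ on $(0,\infty)$ converging to infinity, and a parameter set $\mathcal T$. Let $\mathcal O$ now denote the sheaf of families $(F_{r,\tau})_{r>0,\,\tau\in\mathcal T}$ of holomorphic functions that are locally bounded by $e^{Cr}$, uniformly in $\tau$. All bounds and identities are required only for $\mathfrak U$-almost all $r$.

Let $\mathcal O_z^{<t}$ consist of the germs that are bounded by $e^{r(t-\eta)}$ on some neighbourhood of $z$, for some $\eta>0$. For continuous $\varphi$, let $\mathcal O^{<\varphi}$ be the subsheaf with stalks $\mathcal O_z^{<\varphi(z)}$. Let $\mathbb K\supset\mathbb K^{<t}$ be the corresponding spaces of families of constants.

Let $\mathcal N$ be the quotient of $\pi^{-1}\mathcal O$ whose stalk at $(z,t)$ is $\mathcal O_z/\mathcal O_z^{<t}$. For a complex of sheaves $\mathcal F$ on $Y$, put
$$
\mathbf R\mathcal F=R\Gamma_c(Y,\mathcal F\otimes\mathcal N).
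$$
This functor depends on $\mathfrak U$ and $\mathcal T$, while $\mathcal F$ does not.

**Lemma A.2.** *(i) Let $U\subset X$ be compact, let $0\le\varphi_0\le\varphi_1$ be continuous, and put $Z=\{z\in U,\ \varphi_0(z)\le t<\varphi_1(z)\}$. Then $\mathbf R\mathbb C_Z=R\Gamma(U,\mathcal O^{<\varphi_1}/\mathcal O^{<\varphi_0})$.*

*(ii) If $U$ is polynomially convex and $\varphi$ is continuous and plurisubharmonic on $\mathbb C^m$, then $H^j(U,\mathcal O^{<\varphi})=0$ for $j>0$.*

*Proof.* (i) Every finite-dimensional subspace of $\mathcal O_z$ has a basis adapted to the filtration by the $\mathcal O_z^{<t}$. So on each fibre of $\pi$, the sheaf $\mathcal N$ is a filtered union of finite sums of sheaves $\mathbb C_{\{t\le s\}}$. The compactly supported cohomology of $[\varphi_0,\varphi_1)\cap\{t\le s\}$ is $\mathbb C$ in degree $0$ if $\varphi_0\le s<\varphi_1$, and is zero otherwise. Hence the natural map
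$$
(\mathcal O^{<\varphi_1}/\mathcal O^{<\varphi_0})|_U\to R\pi_!(\mathbb C_Z\otimes\mathcal N)
$$
is an isomorphism on stalks.

(ii) Consider the fine sheaves of families of $(0,j)$-forms $u$ such that $e^{-r\varphi}u$ and $e^{-r\varphi}\bar\partial u$ are locally exponentially small in $L^2$. Hörmander's theorem [H, Section 4.4] solves $\bar\partial$ on a bounded pseudoconvex set with weight $e^{-2r\varphi}$, and with a constant independent of $r$. Applied on small balls, it shows that these sheaves resolve $\mathcal O^{<\varphi}$. Applied on pseudoconvex neighbourhoods of $U$, it gives the vanishing. ∎

### A.2. A decomposition independent of the ultrafilter

Let $\mathfrak S$ be the smallest full subcategory of the unbounded derived category $D(Y)$ that is closed under sums, extensions and the shift $[1]$, and that contains

- $\mathbb C_{\{t<\operatorname{Re}q(z)\}}$, for all holomorphic polynomials $q$ of degree at most $2$;
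- $\mathbb C_V[2m+1]$, for all open $V\subset Y$.

A subcategory generated in this way by a set of objects is the aisle of a t-structure [AJS, N]. That is, every $\mathcal K$ fits in a distinguished triangle
$$
\mathcal S\to\mathcal K\to\mathcal C\to\mathcal S[1],\qquad \mathcal S\in\mathfrak S,\qquad\operatorname{Hom}(\mathfrak S,\mathcal C)=0.\tag{A.1}
$$

**Proposition A.3.** *For every $\mathfrak U$ and $\mathcal T$, we have $H^j\mathbf R\mathcal S=0$ for $j>0$, and $H^j\mathbf R\mathcal C=0$ for $j\le0$.*

*Proof.* The first assertion holds for the first family of generators by Lemma A.2, since $\max(\operatorname{Re}q,0)$ is plurisubharmonic. It holds for the second family because $Y\subset\mathbb R^{2m+1}$. It is preserved by sums, extensions and $[1]$, so it holds on $\mathfrak S$.

Orthogonality to the second family shows that $\mathcal C$ has no cohomology sheaves in degrees below $-2m$. The compact set $\{t\le\operatorname{Re}q\}$ has the neighbourhood basis $\{t<\operatorname{Re}q+\eta\}$, $\eta>0$. So orthogonality to the first family gives
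$$
H^j(\{t\le\operatorname{Re}q\},\mathcal C)=0\qquad(j\le0).\tag{A.2}
$$

The commuting operators $\nabla^q_k=\partial_k-r\,\partial_kq$ act on $\mathcal N$. Conjugate them by $e^{rq}$ and apply the holomorphic Poincaré lemma on small balls. This shows that their Koszul complex $\mathcal N^\bullet$ resolves the sheaf generated by the constant multiples of $e^{rq}$, whose stalks are $\mathbb K/\mathbb K^{<t-\operatorname{Re}q(z)}$. That sheaf is a filtered union of finite sums of sheaves $\mathbb C_{\{t\le\operatorname{Re}q+s\}}$. By (A.2),
$$
H^j_c(Y,\mathcal C\otimes\mathcal N^\bullet)=0\qquad(j\le0).
$$

Suppose that the second assertion fails for $\mathfrak U$. Let $j\le0$ be the least degree in which it fails for some $\mathcal T$. For every $\mathcal T$ and $q$, the Koszul spectral sequence identifies $H^j_c(Y,\mathcal C\otimes\mathcal N^\bullet)$ with the joint kernel of the $\nabla_k^q$ on $H^j\mathbf R\mathcal C$. So all these joint kernels vanish. This contradicts Proposition B.1. ∎

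### A.3. Proof of Theorem A.1

Translate the functions so that $z_r=z_0$, and replace $\varphi_k$ by $\varphi_k+\eta$. After multiplying by $e^{Cr}$ and enlarging $A$, we may assume that $c$ and the values of the $\varphi_k$ on $X$ lie in $(0,A)$. Take $\mathcal T$ to be a point. Let $\mathcal K$ be the complex
$$
\bigoplus_i\mathbb C_{U_i\times[0,A)}\xrightarrow{\ (a_{ki})\ }\bigoplus_{k\ge1}\mathbb C_{\{z\in V_k,\ \varphi_k\le t<A\}}
$$
in degrees $0$ and $1$. The form $\ell_0$ defines a morphism $\mathcal K\to\mathcal P:=\mathbb C_{\{z_0\}\times[c,A)}$.

By Lemma A.2, the classes in $H^0\mathbf R\mathcal K$ are represented exactly by the tuples $F_i\in\mathcal O^{<A}(U_i)$ with $\ell_k(F)\in\mathcal O^{<\varphi_k}(V_k)$ for all $k\ge1$. Call $\ell_0(F)(z_0)\in\mathbb K^{<A}/\mathbb K^{<c}$ the *value* of the class.

By hypothesis, there is a class with nonzero value for one ultrafilter $\mathfrak U$. It suffices to find such a class for every ultrafilter $\mathfrak U'$. Indeed, if the conclusion of the theorem failed on an unbounded set of $r$, we could take $\mathfrak U'$ to contain that set.

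Let $\mathcal N_0$ be the sheaf on $\{z_0\}\times[0,\infty)$ with stalks $\mathbb K/\mathbb K^{<t}$. The Koszul complex of the multiplications by the components of $z-z_0$ on $\mathcal N$ is a left resolution of $\mathcal N_0$. So Proposition A.3 shows that, for every ultrafilter, both maps
$$
H^0\mathbf R\mathcal K\longleftarrow H^0\mathbf R\mathcal S\longrightarrow H^0_c(Y,\mathcal S\otimes\mathcal N_0)\tag{A.3}
$$
are surjective. The value of a class coming from $\mathcal S$ is computed through the right-hand map, followed by
$$
H^0_c(Y,\mathcal S\otimes\mathcal N_0)\to H^0_c(Y,\mathcal P\otimes\mathcal N_0)=\mathbb K^{<A}/\mathbb K^{<c}.\tag{A.4}
$$

Thus (A.4) is nonzero for $\mathfrak U$. The sheaf $\mathcal N_0$ is a filtered union of finite sums of sheaves $\mathbb C_{\{z_0\}\times[0,s]}$. Hence, for some $s\in[c,A)$, the map
$$
H^0(\{z_0\}\times[0,s],\mathcal S)\to H^0(\{z_0\}\times[0,s],\mathcal P)=\mathbb C
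$$
is nonzero. This statement does not involve the ultrafilter.

For $\mathfrak U'$, the family $e^{rs}$ defines a morphism $\mathbb C_{\{z_0\}\times[0,s]}\to\mathcal N_0$. So $e^{rs}$ lies in the image of (A.4), and it is nonzero there. By (A.3), it is the value of a class in $H^0\mathbf R\mathcal K$. ∎

## Appendix B. Existence of Gaussian classes

**Proposition B.1.** *Fix $\mathfrak U$, and let $\mathcal C$ be a complex on $Y$ that is bounded below. Suppose that $H^j\mathbf R\mathcal C\ne0$ for some parameter set. Then, for some parameter set and some $q$ of degree at most $2$, a nonzero class in $H^j\mathbf R\mathcal C$ is annihilated by $\nabla^q_1,\dots,\nabla^q_m$.*

We obtain this class by averaging a given one over $m$ commuting Heisenberg translations. The work lies in finding directions in which the translates decay.

### B.1. Heisenberg translations

For $a=(\alpha,\beta)\in\mathbb C^{2m}$ put
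$$
W(a)F(z)=e^{r(\alpha\cdot z+\alpha\cdot\beta/2)}F(z+\beta),\qquad[a,a']=\alpha'\cdot\beta-\alpha\cdot\beta'.
$$
Then $W(a)W(a')=e^{r[a,a']/2}W(a+a')$. An *operator of size $\varepsilon$* takes families indexed by $\mathcal T$ to families indexed by another set $\mathcal T'$. It is given by finite sums
$$
(LF)_{r,\tau'}=\sum_lc_lW(a_l)F_{r,\tau_l},\qquad|a_l|\le\varepsilon,\quad\sum_l|c_l|\le e^{\varepsilon r},
$$
where all the data may depend on $r$ and $\tau'$. Errors $O(e^{-r})$ vanish in $\mathcal N$. So, by using Riemann sums, we may also allow the integrals that occur below.

Take $\mathcal C$ to consist of c-soft sheaves. The sheaves $\mathcal C^j\otimes\mathcal N$ are then c-soft [KS, Lemma 3.1.2]. So a nonzero class is represented by a compactly supported section $x$ of $\mathcal C^j\otimes\mathcal N$ that is closed but not exact. Choose $A$ with $\operatorname{supp}x\subset X\times[0,A)$. Cover $X\times[0,A]$ by finitely many compact sets, near each of which $x$ is a finite sum $\sum_i\sigma_i\otimes F_i$.

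Such a sum vanishes at $(z,t)$ exactly when certain constant linear combinations of the $F_i$ lie in $\mathcal O_z^{<t}$. This condition persists near $(z,t)$ when an operator of small size is applied to all the $F_i$. By compactness we obtain two facts.

- There is $\varepsilon_0>0$ such that every $L$ of size $2\varepsilon_0$ defines a closed section $Lx=\sum_i\sigma_i\otimes LF_i$.
- If a section $x'$, presented in this way, is exact, then $Lx'$ is exact for all $L$ of sufficiently small size. (Apply $L$ to a primitive.)

We regard all the $F_i$ as one function $F$ on a finite disjoint union $Z$ of compact sets, whose interiors contain the sets on which the $F_i$ are used. After shrinking $\varepsilon_0$, the function $F$ is holomorphic and bounded by $e^{Cr}$ on the $3\varepsilon_0$-neighbourhood of $Z$.

On the ball $B=\{|a|\le\varepsilon_0\}$ define
$$
g(a)=\inf\{s>-\varepsilon_0:\ e^{-rs}W(a)x\text{ is exact}\}.
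$$
This function is bounded, and $g(0)\ge0$. The second fact above and the group law show that $g$ is upper semicontinuous. By a finite covering they also give the following, for any compact $B'\subset B$ and any continuous $\psi>g$ on $B'$:
$$
a_l\in B',\quad\sum_l|c_l|e^{r\psi(a_l)}\le1\qquad\Longrightarrow\qquad Lx\text{ is exact}.\tag{B.1}
$$

**Lemma B.2.** *Let $\psi>g$ be continuous on $B$, let $\eta>0$, and let $a_1,\dots,a_M\in B$ satisfy $g(a_i)>-\varepsilon_0$. For $\mathfrak U$-almost all $r$ there are $\tau_1,\dots,\tau_M$ and a linear functional $\Lambda$ on the bounded functions on $Z$, of norm at most $e^r$, such that*
$$
|\Lambda(W(a)F_{r,\tau})|\le e^{r\psi(a)}\quad(a\in B,\ \tau\in\mathcal T),\qquad|\Lambda(W(a_i)F_{r,\tau_i})|\ge e^{r(g(a_i)-\eta)}.
$$

*Proof.* Define the seminorm
$$
p_r(G)=\inf\Big\{\sum_l|c_l|e^{r\psi(b_l)}+e^r\sup_Z\Big|G-\sum_lc_lW(b_l)F_{r,\tau_l}\Big|\Big\},
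$$
where the infimum is over finite sums with $b_l\in B$. Let $-\varepsilon_0<s<g(a_i)$. If $p_r(W(a_i)F_{r,\tau})<e^{rs}$ for almost all $r$ and all $\tau$, then (B.1) shows that $e^{-rs}W(a_i)x$ is exact. That contradicts the definition of $g$. So for almost all $r$ the opposite inequality holds for some $\tau_i$.

By Hahn–Banach there is $\Lambda_i$ with $|\Lambda_i|\le p_r$ and equality at $W(a_i)F_{r,\tau_i}$. Put $\Lambda=M^{-1}\sum_i t_i\Lambda_i$, with the $t_i$ independent and uniform in the unit disc. With positive probability, this loses at most a factor $2M^2$ at each of the $M$ vectors. ∎

### B.2. A rank estimate

The next lemma is a quantitative form of Bernstein's inequality for modules over the Weyl algebra. The proof follows Joseph's argument for that inequality; see [KL, Chapter 8].

**Lemma B.3.** *For each $A$ there are $c,C>0$ with the following property. Let $R\ge C$, and let $f$ be holomorphic on $\{|b|\le2\}\subset\mathbb C^{2m}$, with $|f|\le e^{AR}$ and $|f(0)|\ge e^{-R}$. Then there is a set of at most $R^C$ points in the unit ball on which the matrix*
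$$
k(w,w')=e^{R[w,w']/2}f(w+w')
$$
*has at least $cR^m$ singular values above $e^{-CR}$.*

*Proof.* Let $l=\lfloor c_1R\rfloor$, with $c_1$ small. For $j\in\{0,\dots,l-1\}^{2m}$ put $b_j=j/(8ml)$, and define $w_j$ by $[w_j,b]=16\pi im\,(j\cdot b)/R$. These points have norm at most $1/4$, and $(e^{R[w_j,b_{j'}]})$ is the discrete Fourier matrix. Let $\mathcal W=\{w_j\}$.

The sub-mean value inequality gives $\int\log^-|f|\le CR$. Average over translations of length at most $1/4$. For some translate of $\{b_j\}$, at least half of the points satisfy $|f|\ge e^{-CR}$. Call the set of these points $\mathcal B$. We use the points of $\pm\mathcal W$ and $\mathcal B\pm\mathcal W$.

Suppose that $k$ is within $\varepsilon$ of a matrix of rank $N$. For $b\in\mathcal B$, $w\in\mathcal W$ and $w'\in-\mathcal W$, set
$$
k_b(w,w')=e^{R[b,w']/2}\,k(w,b+w')=e^{R[w,b]/2}\,k(w+b,w').
$$
By the first expression, the columns of $k_b$ lie within $e^{CR}\varepsilon$ of a space of dimension $N$ that does not depend on $b$. By the second, so do the rows. Hence all the $k_b$ lie within $e^{CR}\varepsilon$ of one space of dimension $N^2$.

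On the other hand, $k_b(w,-w)=e^{R[w,b]}f(b)$. As a matrix indexed by $\mathcal W\times\mathcal B$, this has $\#\mathcal B$ singular values above $e^{-CR}$. If $\varepsilon=e^{-C'R}$ with $C'$ large, we conclude that $N^2\ge l^{2m}/2$. ∎

### B.3. Directions of decay

We use sup-convolution and Alexandrov's theorem, as in the theory of viscosity solutions [CIL]. Identify $\mathbb C^{2m}$ with $\mathbb R^{4m}$. In this appendix $J$ denotes the invertible antisymmetric matrix with $\langle a,Jb\rangle=\frac12\operatorname{Re}[a,b]$. Put
$$
c(u)=\max_{a\in B}\big(g(a)+\langle a,Ju\rangle-\kappa|a-u|^2\big).
$$
Fix $\kappa\ge1$ large, and then restrict $u$ to a small ball about $0$. Comparison with $a=0$ shows that every maximizer $a$ has $g(a)>-\varepsilon_0$, and that $u$ and $v=a-u$ have length at most $\varepsilon_0/20$. Moreover
$$
g(a+b)\le g(a)+\langle\gamma,b\rangle+\kappa|b|^2\quad(a+b\in B),\qquad\gamma=2\kappa v-Ju.\tag{B.2}
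$$

**Lemma B.4.** *The set of all these vectors $v$ has upper box dimension at most $2m$.*

*Proof.* Put $v'=(4\kappa+J)^{-1}(2\kappa+J)v$ and $u'=a-v'$. Then $|v'|\le|v|$ and $\gamma+Ju'=4\kappa v'$. Take $M$ maximizers $a_i$ whose vectors $v_i'$ are $\rho$-separated, with $\rho$ small. We must show that $M\le C\rho^{-2m}$.

Let $\mu=\vartheta\rho$, where $\vartheta$ is a small constant. Apply Lemma B.2 with $\eta=\mu^2$, taking for $\psi$ the minimum of the $M$ paraboloids (B.2), plus $\mu^2$. Let $\gamma_i(\cdot)$ be the complex linear form with real part $\langle\gamma_i,\cdot\rangle$. The holomorphic functions
$$
f_i(b)=e^{-r(g(a_i)+\gamma_i(b))}\,\Lambda\big(W(a_i+b)F_{r,\tau_i}\big)
$$
satisfy $|f_i(b)|\le e^{r(\kappa|b|^2+\mu^2)}$ and $|f_i(0)|\ge e^{-\mu^2r}$. Apply Lemma B.3 to $f_i(\mu\,\cdot)$ with $R=\mu^2r$, and rescale. This gives finite sets $\Gamma_i$ in the ball of radius $\mu$.

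Form the matrix with rows $(j,w)$, $w\in\Gamma_j$, columns $(i,w')$, $w'\in\Gamma_i$, and entries
$$
\Lambda\big(W(v'_j+w)\,W(u_i'+w')F_{r,\tau_i}\big).
$$
Divide row $(j,w)$ by $\exp(2\kappa r|v_j'+w|^2)$. Divide column $(i,w')$ by
$$
\exp r\big(\langle v_i',J(u_i'+w')\rangle+g(a_i)+\langle\gamma_i,w'\rangle-2\kappa|v_i'|^2\big).
$$
Put $b=v_j'+w-v_i'$. Since $\gamma_i+Ju_i'=4\kappa v_i'$, the resulting entry has modulus
$$
e^{-2\kappa r|b|^2}\,\big|e^{r[b,w']/2}f_i(b+w')\big|.
$$

If $i\ne j$, then $|b|\ge\rho-\mu$, and this is at most $e^{-\kappa\rho^2r/2}$ for small $\vartheta$. The block with $i=j$ is the matrix of Lemma B.3, up to unimodular row and column factors and the row factors $e^{-2\kappa r|w|^2}$. So it has at least $c(\mu^2r)^m$ singular values above $e^{-C\mu^2r}$, where $c$ and $C$ depend only on $m$ and $\kappa$. Choose $\vartheta$ with $C\vartheta^2<\kappa/4$. The matrix has size polynomial in $r$, so for small $\rho$ it has at least $Mc(\mu^2r)^m$ singular values above $e^{-r}$.

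On the $\varepsilon_0$-neighbourhood of $Z$, approximate the functions $W(u'_i+w')F_{r,\tau_i}$ by piecewise Taylor polynomials of degree $C'r$. This shows that the matrix is entrywise within $e^{-2r}$ of a matrix of rank at most $C''r^m$, with $C''$ independent of $\rho$ and $M$. Hence $Mc\mu^{2m}\le C''$. ∎

The function $c(u)+\kappa|u|^2$ is convex. By Alexandrov's theorem, $c$ has a second order expansion and a differentiable gradient at almost every $u$. Call the Hessian $H$. At these points
$$
\nabla c(u)+Ju=(2\kappa-J)v .
$$
Suppose that $H+J$ had rank greater than $2m$ on a set of positive measure. Restrict $\nabla c+Ju$ to a subset of positive measure on which it is Lipschitz, slice by $(2m+1)$-planes, and apply the area formula [F, 3.1.8 and 3.2.3]. The image would have positive $(2m+1)$-dimensional measure, contrary to Lemma B.4.

So we may fix such a point $u_0$ with $\operatorname{rank}(H+J)\le2m$, and a maximizer $a_0$ for it. Testing the maximum that defines $c(u_0+b)$ with $a=a_0+b$ gives
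$$
g(a_0+b)\le g(a_0)+\operatorname{Re}\gamma(b)+\tfrac12\langle Hb,b\rangle+o(|b|^2)\tag{B.3}
$$
for some complex linear form $\gamma$.

**Lemma B.5.** *There are a complex symmetric matrix $\mathsf Q$ and a basis $b_1,\dots,b_m$ of the subspace $\{\alpha=-\mathsf Q\beta\}$ such that the matrix $(\langle Hb_k,b_l\rangle)$ is negative definite.*

*Proof.* The matrices $H\pm J$ are transposes of each other. So both kernels have dimension at least $2m$. They meet only in $0$, and are therefore complementary. On each kernel the symmetric form $H$ agrees up to sign with the antisymmetric form $J$, so both forms vanish there.

Choose bases $p_k$ of $\ker(H+J)$ and $p'_k$ of $\ker(H-J)$ with $\langle Jp_k,p_l'\rangle=\delta_{kl}$. On the real span of the $2m$ vectors $p_k+p_k'$, the form $\operatorname{Re}[\cdot,\cdot]$ vanishes and $H$ is negative definite. This span contains a real $m$-plane on which $\operatorname{Im}[\cdot,\cdot]$ also vanishes. A basis of that plane lies in a complex Lagrangian subspace.

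Negative definiteness is an open condition. So we may perturb the vectors to a complex basis of this subspace, and then perturb the subspace to one of the stated form. ∎

### B.4. Proof of Proposition B.1

For $s\in\mathbb C^m$ write $b(s)=\sum_ks_kb_k$, and put
$$
F^0=e^{-rg(a_0)}W(a_0)F,\qquad V(s)=e^{-r(\gamma(b(s))+[b(s),a_0]/2)}\,W(b(s)).
$$
The $V(s)$ form a commutative group. Its generators span the same space as $\nabla^q_1,\dots,\nabla_m^q$, for a polynomial $q$ with Hessian $\mathsf Q$ that is independent of $r$. Also
$$
V(s)F^0=e^{-r(g(a_0)+\gamma(b(s)))}\,W(a_0+b(s))F.
$$
By (B.3) and Lemma B.5, for small $s$,
$$
g(a_0+b(s))-g(a_0)-\operatorname{Re}\gamma(b(s))\le\sum_k\big(-c(\operatorname{Re}s_k)^2+C(\operatorname{Im}s_k)^2\big).\tag{B.4}
$$

Fix a small $\varepsilon$. Consider the family
$$
G_{b}=\int_{[-\varepsilon,\varepsilon]^m}V(s)W(b)F^0\,ds,\qquad|b|\le\varepsilon_1,
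$$
with parameter set $\mathcal T\times\{|b|\le\varepsilon_1\}$. For small $\varepsilon_1$ and $\eta$, the family $e^{\eta r}G$ defines a closed section $x'$.

Each $\nabla_k^qG_b$ is a constant linear combination of integrals over the faces of the cube. On the faces, the right side of (B.4) is at most $-c\varepsilon^2$. So if $\varepsilon_1$ and $\eta$ are small compared with $\varepsilon^2$, then (B.1) and (B.3) show that $\nabla_k^qx'$ is exact. It remains to prove that $x'$ itself is not exact.

Suppose that it is. Choose $b^*(y)$, linear in $y\in\mathbb R^m$, with $[b(s),b^*(y)]=iy\cdot s$. Then
$$
W(-b^*(y))\,V(s)\,W(b^*(y))=e^{iry\cdot s}V(s),
$$
and hence
$$
\Big(\frac r{2\pi}\Big)^m\int_{[-y_0,y_0]^m}W(-b^*(y))\,G_{b^*(y)}\,dy=\int_{[-\varepsilon,\varepsilon]^m}\prod_k\frac{\sin(ry_0s_k)}{\pi s_k}\,V(s)F^0\,ds.\tag{B.5}
$$
On the left, $G$ is acted on by an operator whose size tends to $0$ with $y_0$. So for small $y_0$, the section defined by $e^{\eta r}$ times (B.5) is exact.

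Let $\Gamma_\pm$ be shallow arcs from $-\varepsilon$ to $\varepsilon$ in $\pm\operatorname{Im}s\ge0$, meeting the real axis only at their ends. For holomorphic $f$, Cauchy's formula gives
$$
f(0)=\int_{-\varepsilon}^\varepsilon\frac{\sin(ry_0s)}{\pi s}f(s)\,ds+\frac1{2\pi i}\Big(\int_{\Gamma_-}e^{-iry_0s}f(s)\,\frac{ds}s-\int_{\Gamma_+}e^{iry_0s}f(s)\,\frac{ds}s\Big).
$$
Apply this to $V(s)F^0$ in each variable. It expresses $F^0$ as (B.5) plus finitely many integrals, in each of which at least one variable runs over an arc. If the arcs are shallow enough, then
$$
-c(\operatorname{Re}s)^2+C(\operatorname{Im}s)^2-y_0|\operatorname{Im}s|
$$
has a negative maximum on them. By (B.1) and (B.4), each of these integrals defines an exact section, even after multiplication by $e^{\eta'r}$ for some $\eta'\in(0,\eta)$.

Thus $e^{-r(g(a_0)-\eta')}W(a_0)x$ is exact. Since $g(a_0)>-\varepsilon_0$, this contradicts the definition of $g(a_0)$. ∎
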